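\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\title[Stability of de Sitter flux compactifications]{Nonlinear stability of flux compactifications over asymptotically de {S}itter spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{note}[thm]{Remark}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lin}{\mathcal{P}}
\newcommand{\Ups}{\Upsilon}

\begin{document}

\begin{abstract}
We prove that the product of an asymptotically de Sitter vacuum spacetime with a compact Einstein manifold carrying a magnetic flux is nonlinearly stable. We assume that the scalar fields in the Kaluza-Klein spectrum have positive mass and that the compact factor supports no electric flux. No symmetry is imposed on the perturbations. As a consequence, the cosmic no-hair property fails for an open set of solutions of the Einstein-Maxwell equations in every dimension greater than four.
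\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The product of de Sitter space with a compact Einstein manifold $K$, threaded by a magnetic flux, solves the Einstein equations with a positive cosmological constant. Solutions of this type go back to Freund and Rubin \cite{FR} and are the simplest models of an accelerating universe with extra dimensions. In this paper we prove their nonlinear stability. The unknowns are a Lorentzian metric $g$ and a $q$-form $F$ on a manifold of dimension $D=n+q$, where $n\geq3$ and $q=\dim K\geq2$. The equations are
\begin{equation}
\label{eq:einstein}
\Ric(g)=F\cdot F+\frac{2\Lambda-(q-1)|F|^2}{D-2}\,g,\qquad dF=0,\qquad \dive_gF=0.
\end{equation}
Here $(F\cdot F)(v,w)=\langle\iota_vF,\iota_wF\rangle$, with the usual inner product on forms. For $q=2$ these are the Einstein-Maxwell equations.

Our starting point is the linear theory on asymptotically de Sitter spaces. Vasy \cite{Vasy} showed that solutions of the Klein-Gordon equation $(\Box-\lambda)u=0$ on such a space have expansions in a boundary defining function $x$, with leading exponents
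\[
s_\pm(\lambda)=\frac{n-1}{2}\pm\sqrt{\frac{(n-1)^2}{4}+\lambda}.
\]
They therefore decay when the squared mass $-\lambda$ is positive. Baskin \cite{Baskin} described the forward fundamental solution, with a view to nonlinear equations. Semilinear equations were then treated in \cite{Baskin2} and \cite{HVsemi}.

For the Einstein equations themselves, the stability of de Sitter space is due to Friedrich \cite{Friedrich} in dimension four and to Anderson \cite{Anderson} and Ringstr\"om \cite{Ringstrom} in higher dimensions. Svedberg \cite{Svedberg} included a Maxwell field, and finer asymptotics were obtained in \cite{Cicortas} and \cite{Leimbacher}. In these solutions every direction expands and the matter disperses. The cosmic no-hair conjecture \cite{GH,Wald,AR} predicts that generic future complete solutions behave in this way.

Less is known when some directions stay compact. Penrose \cite{Penrose} argued that extra dimensions should be classically unstable. Stability has since been proved for the product of a high-dimensional Minkowski space with a manifold of special holonomy \cite{ABWY}, for $\reals^{1+3}\times S^1$ \cite{HSW}, and, under a symmetry assumption, for the product of the Milne model with a torus \cite{BFK}. All of these have $\Lambda=0$ and a Ricci-flat compact factor.

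The linear perturbations of flux vacua were computed in \cite{DFGHM} and, for de Sitter space, by Bousso, DeWolfe, and Myers \cite{BDM}; see also \cite{HLZ}. They form an infinite tower of Klein-Gordon and higher spin fields. We know of no earlier nonlinear stability theorem for these spacetimes. The tower is coupled quasilinearly, the expansion does not redshift derivatives along $K$, and the usual wave gauge has exponentially growing modes.

Let $p=n-1$, and let $(K,g_K)$ be compact, connected, and oriented. We fix $b>0$ and suppose that
\[
\Ric(g_K)=\rho\,g_K,\qquad \rho=p+b^2,\qquad 2\Lambda=(D-2)p+(q-1)b^2.
\]
Set $F_0=b\vol_K$. Then $(g_X+g_K,F_0)$ solves \eqref{eq:einstein} whenever $\Ric(g_X)=p\,g_X$. Write $\nu=b^2/(D-2)$. Let $\Delta\geq0$ be the Hodge Laplacian of $K$ and $\Delta_L$ its Lichnerowicz Laplacian. We make four assumptions:
\begin{enumerate}
\item[(S1)] $(p-1)(q-1)\nu>p$,
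\item[(S2)] every positive eigenvalue of $\Delta$ on functions exceeds $2p+2n(q-1)\nu$, except possibly the first one when $K$ is a round sphere,
\item[(S3)] $\Delta_L-2\rho$ is positive definite on transverse trace-free tensors, and
\item[(S4)] $H^n(K;\reals)=0$.
\end{enumerate}
The first three say that the scalar fields in the tower have positive squared mass. If one of these masses is negative, the linearized equations have growing solutions which are not pure gauge \cite{BDM,HLZ}. These assumptions are thus optimal apart from borderline cases. The fourth rules out conserved electric fluxes through cycles of $K$.

Our main result is the following.

\begin{thm}
\label{thm:main}
Assume \textup{(S1)--(S4)}. Let $(X,g_X)$ be an $n$-dimensional asymptotically de Sitter space with $\Ric(g_X)=p\,g_X$, and let $\Sigma$ be a time slice of $X$. There are $\alpha>0$, an integer $N$, and a neighborhood in $H^N(\Sigma\times K)$ of the initial data of $(g_X+g_K,F_0)$ with the following property.

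For every smooth solution of the constraint equations in this neighborhood, the maximal globally hyperbolic development is future and past causally geodesically complete. It is the union of a compact set and two ends $[t_0,\infty)\times\Sigma\times K$, on which
\begin{align*}
g&=H^{-2}(-dt^2+e^{2t}\gamma_\pm)+g_K'+O(e^{-\alpha t}),\\
F&=b'\vol_{g_K'}+O(e^{-\alpha t}).
\end{align*}
Here $\gamma_\pm$ are smooth metrics on $\Sigma$, and $g_K'$ is a constant multiple of $g_K$. The triple $(H,g_K',b')$ is close to $(1,g_K,b)$ and is determined by the total flux of the data.
\end{thm}

With $y\in\Sigma$ and $z\in K$, the errors are measured in the frame $\partial_t$, $e^{-t}\partial_y$, $\partial_z$. The bounds also hold for all derivatives in $(t,y,z)$. Any $\alpha<\min(1,\Re s_-(-m_*^2))$ is admissible, where $m_*^2$ is the least of the positive squared masses found in Sections~\ref{sec:linear} and \ref{sec:scalar}.

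For $K=S^2$ the assumptions reduce to $b^2>n(n-1)/(n-2)$. In particular, the six-dimensional Einstein-Maxwell vacuum $dS_4\times S^2$ is stable for $b^2>6$. We obtain the following consequence.

\begin{thm}
\label{thm:hair}
Let $D\geq5$ and $\Lambda>0$. There is a nonempty open set of initial data on $S^{D-3}\times S^2$ for the Einstein-Maxwell equations whose developments are causally geodesically complete and approach de Sitter space along no causal curve. In each of them $|F|^2$ tends to a positive constant along every inextendible causal curve.
\end{thm}

The cosmic no-hair conjecture therefore does not extend to the Einstein-Maxwell equations in any dimension greater than four. Theorem~\ref{thm:hair} says nothing about dimension four.

The proof uses the linearized equations only for perturbations which are constant in $y$. This is the reduction to the indicial operator that underlies the expansions in \cite{Vasy,Baskin}; cosmologists use it as a long wavelength approximation \cite{SB}. We follow Hintz and Vasy \cite{HV} in removing growing pure gauge solutions by modifying the gauge. Unlike \cite{HV} and \cite{HPV}, we need no constraint damping. We combine decay in a low norm with slow growth in a high norm, as in \cite{RS} and \cite{Fang}, and the iteration is modeled on that of Moser \cite{Moser}.

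The paper has three parts. Sections~\ref{sec:vacua} through \ref{sec:kg} collect the tools. The construction of the solution is outlined in Section~\ref{sec:outline} and occupies Sections~\ref{sec:linear} through \ref{sec:full}. Section~\ref{sec:complete} proves Theorems~\ref{thm:main} and \ref{thm:hair}.

\section{Asymptotically de Sitter spaces and flux vacua}
\label{sec:vacua}

We use the class of spaces studied in \cite{Vasy} and \cite{Baskin}.

\begin{defn}
An \emph{asymptotically de Sitter space} is a compact connected manifold $X$ with boundary $Y_+\sqcup Y_-$ and a Lorentzian metric $g_X$ on its interior. In a collar of the boundary we require that
\[
g_X=\frac{-dx^2+\gamma(x)}{x^2},
\]
where $\gamma(x)$ is a family of Riemannian metrics, smooth down to $x=0$. We also require that every null geodesic tends to $Y_-$ at one end and to $Y_+$ at the other.
\end{defn}

Such a space is foliated by compact spacelike Cauchy hypersurfaces which near the boundary are the level sets of $x$ (see \cite[Section 1]{Vasy}). We call the leaves \emph{time slices}. They are diffeomorphic to $Y_\pm$. De Sitter space is the basic example. We make no assumption about caustics.

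Initial data for \eqref{eq:einstein} consist of the induced metric, the second fundamental form, and the pullbacks of $F$ and of its contraction with the unit normal. Since $F$ is closed, its \emph{total flux} $Q=\int_{\{y\}\times K}F$ does not depend on $y$ and is conserved.

If $\Ric(g_X)=pH^2g_X$ and $\Ric(g_K)=\rho g_K$, then $(g_X+g_K,b\vol_K)$ solves \eqref{eq:einstein} precisely when
\begin{equation}
\label{eq:vacua}
\rho=pH^2+b^2,\qquad 2\Lambda=(D-2)pH^2+(q-1)b^2.
\end{equation}
Replacing $(g,F,\Lambda)$ by $(H^2g,H^{q-1}F,H^{-2}\Lambda)$ normalizes $H$ to $1$. With this normalization we set
\begin{equation}
\label{eq:m0}
m_0^2=2pq\nu-2\rho=2(p-1)(q-1)\nu-2p,
\end{equation}
so that (S1) reads $m_0^2>0$.

\begin{lem}
\label{lem:flux}
Fix $\Lambda$, and let $g_K$ vary by constant multiples. If \textup{(S1)} holds, then $Q$ is a smooth parameter on the curve of solutions of \eqref{eq:vacua} near the given one.
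\end{lem}

\begin{proof}
Along this curve $(D-2)\rho=2\Lambda+pb^2$, and $Q$ is a constant multiple of $b\rho^{-q/2}$. Hence $d\log Q/d\log b=1-pq\nu/\rho=-m_0^2/(2\rho)\neq0$.
\end{proof}

Assumptions (S1)--(S4) persist along this curve. The eigenspaces of $K$ do not change under scaling, and all constants below are locally uniform in $b$.

\begin{note}
\label{rem:examples}
If $K$ has constant curvature, then $\Delta_L-2\rho=\nabla^*\nabla+2\rho/(q-1)$ on trace-free tensors, so (S3) holds. The second positive eigenvalue of $\Delta$ is $6\rho$ on $S^2$ and $4\rho$ on $S^3$, and in both cases (S2) holds for all $b$. Thus (S1) is the only condition for $S^2$, and for $S^3$ when $n\geq4$.
\end{note}

\section{$0$-geometry and the indicial operator}
\label{sec:zero}

Let $Y$ be a compact connected manifold of dimension $p$ with a metric $\gamma_*$, and let $Z=Y\times K$. On $[0,\infty)_t\times Z$ we use the local frames
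\begin{equation}
\label{eq:frame}
\partial_t,\qquad e^{-t}\partial_{y^i},\qquad\partial_{z^a}.
\end{equation}
With $x=e^{-t}$, the vector fields of the first two kinds span the $0$-vector fields used in \cite{Vasy,Baskin}. We call all of the vector fields \eqref{eq:frame} \emph{$0$-derivatives}.

Tensors are always represented by their components in \eqref{eq:frame}. They thereby become $t$-dependent sections of fixed bundles over $Z$. We write $|T|_{k,I}$ for the $C^k$ norm on $I\times Z$, omitting $I$ when it is understood, and $\|T(t)\|_k$ for the $H^k(Z)$ norm. These norms involve the ordinary derivatives $\partial_y$, without the factor $e^{-t}$.

We write $\Psi=(g,F)$ and abbreviate \eqref{eq:einstein} to $\E(\Psi)=0$. For a metric $\gamma$ on $Y$ our model is
\[
g_\gamma=-dt^2+e^{2t}\gamma+g_K,\qquad\Psi_\gamma=(g_\gamma,F_0).
\]

The frame \eqref{eq:frame} has constant structure coefficients. The components of $\E(\Psi)$ are therefore fixed smooth functions of $\Psi$ and its $0$-derivatives of order at most two. The \emph{indicial operator} $\E^0$ is obtained by setting to zero every derivative that involves $y$. Its value at $y$ is the result of applying $\E$ to the translation invariant field on $\reals\times T_yY\times K$ obtained by freezing $\Psi$ at $y$. Because $-dt^2+e^{2t}|dy|^2$ is a part of de Sitter space,
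\begin{equation}
\label{eq:freeze}
\E^0(\Psi_\gamma)=0,\qquad|\E(\Psi)-\E^0(\Psi)|_{k,I}\lesssim e^{-\inf I}.
\end{equation}
The estimate holds whenever $\Psi$ and $g^{-1}$ are bounded in $C^{k+2}$. We define the indicial Lie derivative $\Lie^0_\xi$ in the same way, and it satisfies the analogous estimate.

\begin{lem}
\label{lem:flow}
Let $\xi$ be a compactly supported vector field on $(0,\infty)\times Z$ with $|\xi|_4\leq1$, and let $\Phi$ be its time-one flow. For tensors $T$ in a bounded subset of $C^4$ and all $N\geq1$,
\begin{gather*}
|\Phi^*T|_N\leq C_N(|T|_N+|\xi|_{N+1}),\\
|\Phi^*T-T|_3\lesssim|\xi|_4,\qquad|\Phi^*T-T-\Lie_\xi T|_1\lesssim|\xi|_3^2.
\end{gather*}
\end{lem}

\begin{proof}
The pullback $T_s=\Phi_s^*T$ by the time-$s$ flow solves $\partial_sT_s=\Lie_\xi T_s$. In the frame \eqref{eq:frame} this is a transport equation whose coefficients are linear in $\xi$ and its first derivatives, with uniform bounds for $t\geq0$. Differentiating it and using interpolation and Gronwall's inequality gives
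\[
|T_s|_N\leq C_N(|T|_N+|\xi|_{N+1}|T|_1).
\]
The other two bounds follow from Taylor's formula in $s$, by applying this inequality to $\Lie_\xi T$ and $\Lie_\xi^2T$.
\end{proof}

\section{The Cauchy problem}
\label{sec:cauchy}

Given $\gamma$ and a smooth tensor $S^\lambda_{\mu\nu}$, symmetric in its lower indices, we impose the gauge condition
\begin{equation}
\label{eq:gauge}
g^{\mu\nu}\left(\Gamma(g)-\Gamma(g_\gamma)-S\right)^\lambda_{\mu\nu}=0.
\end{equation}
Here $\Gamma(g)$ is the Levi-Civita connection. The vector field $\Ups=\tr_{g_\gamma}S$ measures the failure of the model to satisfy \eqref{eq:gauge}.

We recall the standard reduction \cite{CB,FM}. Subtracting from $\Ric(g)$ the symmetrized gradient of the left side of \eqref{eq:gauge} gives a quasilinear wave operator. The evolution equations for the electric and magnetic parts of $F$ are symmetric hyperbolic and transport the constraints on $F$. The Bianchi identity then gives a homogeneous wave equation for the left side of \eqref{eq:gauge}. A solution of the reduced system therefore solves \eqref{eq:einstein} and \eqref{eq:gauge} if its data satisfy the constraints and the gauge condition.

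Let $U$ consist of $g-g_\gamma$, its first $0$-derivatives, and $F-F_0$. Derivatives on $Z$ are taken with the Levi-Civita connection $\nabla$ of $\gamma_*+g_K$. The reduced system has the form
\begin{equation}
\label{eq:system}
\partial_tU=(\mathcal A_0+\mathcal A_1)\nabla U+\mathcal B,
\end{equation}
with a positive symmetrizer depending smoothly on $g$. We use the following features of its coefficients.

The operator $\mathcal A_0\nabla$ consists of the $K$-derivatives in the wave and Maxwell operators of the product metric. Thus $\mathcal A_0$ is parallel and independent of $\gamma$. The coefficient $\mathcal A_1$ is a smooth function of $(U,\gamma,e^{-t})$ and vanishes when $U=0$ and $e^{-t}=0$. The term $\mathcal B$ is a smooth function of $U$, $e^{-t}$, the $2$-jet of $\gamma$, and the $1$-jet of $S$. By \eqref{eq:freeze}, its value at $U=0$ is $O(e^{-t})$ plus a linear function of the $1$-jet of $\Ups$.

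Fix an integer $k_0>\frac12\dim Z+2$.

\begin{lem}
\label{lem:energy}
For each $k\geq k_0$ there are $c,\kappa>0$ with the following properties. Let $|\gamma-\gamma_*|_{k+2}\leq c$, and let $U$ be a smooth solution of \eqref{eq:system} on $[s,t]$, where $s\geq0$.
\begin{enumerate}
\item[(a)] Suppose $|S|_{k+2}\leq1$. As long as $\|U\|_k\leq c$, the solution can be continued, and
\[
\|U(t)\|_k+|U|_{k-k_0,[s,t]}\lesssim e^{\kappa(t-s)}\left(\|U(s)\|_k+|\Ups|_{k+1}+e^{-s}\right).
\]
\item[(b)] Suppose $|S|_2\leq1$, $\|U\|_{C^1}\leq c$, and $\int_s^t\|U\|_{C^1}\leq1$. Then for every $N\geq k$,
\[
\|U(t)\|_N+|U|_{N-k_0,[s,t]}\leq C_Ne^{\kappa(t-s)}\left(1+\|U(s)\|_N+|\gamma|_{N+2}+|S|_{N+1}\right).
\]
\end{enumerate}
\end{lem}

The essential point is that $\kappa$ does not depend on $N$.

\begin{proof}
The Sobolev bound and the continuation in (a) are the usual results for symmetrizable systems \cite[Chapter 16]{Taylor}, with $\mathcal B|_{U=0}$ treated as a source.

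For (b), we write
\[
\left(\partial_t-(\mathcal A_0+\mathcal A_1)\nabla-\partial_U\mathcal B\right)\nabla^NU=\mathcal R_N.
\]
The operator on the left satisfies an $L^2$ energy estimate whose rate is independent of $N$. Since $\mathcal A_0$ is parallel, $[\nabla^N,\mathcal A_0\nabla]$ consists of curvature terms and has order $N-1$. Moreover, $\|\mathcal A_1\|_{C^1}\lesssim\|U\|_{C^1}+e^{-t}$, and $\nabla^N\mathcal B-\partial_U\mathcal B\,\nabla^NU$ contains at most $N-1$ derivatives of $U$. The Moser inequalities therefore give
\[
\|\mathcal R_N\|_0\leq C_N\left((\|U\|_{C^1}+e^{-t})\|U\|_N+\|U\|_{N-1}+1+|\gamma|_{N+2}+|S|_{N+1}\right).
\]
By interpolation, $C_N\|U\|_{N-1}\leq\|\nabla^NU\|_0+C_N'$. The function $\|U\|_{C^1}+e^{-t}$ has integral at most $2$. Gronwall's inequality now gives the Sobolev bound.

In both parts the pointwise bounds follow from Sobolev embedding, after using \eqref{eq:system} to eliminate time derivatives.
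\end{proof}

\section{Klein-Gordon systems}
\label{sec:kg}

The indicial operator of the wave operator on an asymptotically de Sitter space is
\[
\Box_0=\partial_t^2+p\,\partial_t.
\]
We need a decay estimate for $\Box_0+m^2$ that holds for a whole tower of masses.

Consider a sum of eigenspaces of $\Delta$ or $\Delta_L$. Suppose that on the eigenspace with eigenvalue $\mu$ we are given a real $1\times1$ or $2\times2$ matrix $\M(\mu)=O(1+|\mu|)$. We call the resulting operator $\M$ a \emph{mass operator} if the eigenvalues of all these matrices are real and bounded below by some $m_*^2>0$.

\begin{lem}
\label{lem:kg}
Let $\M$ be a mass operator and let $0<\alpha_0<\Re s_-(-m_*^2)$. There is an $\ell$ such that, if $(\Box_0+\M)v=f$ on $[0,T]\times K$, then for all $k$ and all $t\in[1,T]$,
\[
|v|_{k,[t-1,t]}\leq C_k\left(e^{-\alpha_0t}|v|_{k+\ell,[0,1]}+|f|_{k+\ell,[0,T]}\right).
\]
\end{lem}

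\begin{proof}
The solution is expressed through its data and $f$ by the operators $\phi_t(\M)$ and $\partial_t\phi_t(\M)$, where
\[
\phi_t(m^2)=e^{-pt/2}\,\frac{\sinh\left(t\sqrt{p^2/4-m^2}\right)}{\sqrt{p^2/4-m^2}}.
\]
The functions $\phi_t$ and $\partial_t\phi_t$, and their first derivatives in $m^2$, are $O(e^{-\alpha_0t})$ uniformly for $m^2\geq m_*^2$. If a $2\times2$ matrix $M$ has eigenvalues $m_1^2$ and $m_2^2$, then
\[
\phi(M)=\phi(m_1^2)+\phi[m_1^2,m_2^2]\,(M-m_1^2),
\]
where the bracket is the divided difference. Both operators therefore have norm $O((1+|\mu|)e^{-\alpha_0t})$ on the eigenspace of $\mu$.

Summing over the eigenspaces gives the estimate in every Sobolev space on $K$, with a loss of two derivatives. The equation controls higher time derivatives, and Sobolev embedding finishes the proof.
\end{proof}

\section{Outline of the construction}
\label{sec:outline}

We construct the solution on successive intervals $[s,s']$, where $s$ is large, $s'=(1+\theta)s$, and $\theta$ is small. At time $s$ the solution differs from a model $\Psi_\gamma$ by roughly $\epsilon=e^{-\beta s}$, with $0<\beta<1$. Each stage has four steps.

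First we solve the reduced equations up to time $s'$. The difference from the model may grow, but only by the factor $e^{\kappa\theta s}$, which is a small power of $1/\epsilon$.

Second, we observe that at each $y$ this difference solves the linearized indicial equation, up to errors of size roughly $\epsilon^2+e^{-s}$. Here we use the geometric equations \eqref{eq:einstein} rather than the reduced ones. Growing modes that violate the constraints therefore never enter.

Third, the linear theory of Sections~\ref{sec:linear} and \ref{sec:scalar} splits the difference into a Lie derivative, a change of $\gamma$, and a decaying remainder. We remove the first by a diffeomorphism supported near $t=s'$ and absorb the second into the model.

Finally, we control a high Sobolev norm. The linear theory loses derivatives, so we smooth the diffeomorphism and the change of $\gamma$ before using them. The high norm then grows at an exponential rate independent of its order, and interpolation recovers the lost derivatives.

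\section{The linearized equation}
\label{sec:linear}

Let $\Psi_e=(-dt^2+e^{2t}|dy|^2+g_K,F_0)$ on $\reals\times\reals^p\times K$, and let $\Lin$ be the linearization of $\E$ at $\Psi_e$. In this section and the next, all fields are independent of $y$.

\begin{prop}
\label{prop:linear}
Assume \textup{(S1)--(S4)}. There are $\alpha_0\in(0,1)$, $\kappa$, and $\ell$ with the following property. Let $T\geq5$, and let $\psi=(h,G)$ be a smooth perturbation on $0\leq t\leq T$ with $\int_KG=0$ for each $t$. There are a vector field $\xi$ and a constant symmetric matrix $\sigma$, depending linearly and $O(p)$-equivariantly on $\psi$, such that
\begin{equation}
\label{eq:xi}
|\xi|_k+|\sigma|\leq C_ke^{\kappa T}|\psi|_{k+\ell}\qquad\text{for all }k,
\end{equation}
and
\begin{equation}
\label{eq:decay}
|\psi+\Lie_\xi\Psi_e-(e^{2t}\sigma,0)|_{1,[T-4,T]}\lesssim e^{-\alpha_0T}|\psi|_{\ell,[0,1]}+e^{\kappa T}|\Lin\psi|_\ell.
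\end{equation}
\end{prop}

The masses that appear in the proof are those of \cite{DFGHM,BDM,HLZ}. We derive them again because we need to allow a source and to control every component of $\psi$.

We write $v\approx0$ if $|v|_k\leq C_ke^{\kappa T}|\Lin\psi|_{k+\ell}$ for all $k$. We call $v$ \emph{negligible} if, for all $k$ and $t\in[1,T]$,
\[
|v|_{k,[t-1,t]}\leq C_k\left(e^{-\alpha_0t}|\psi|_{k+\ell,[0,1]}+e^{\kappa T}|\Lin\psi|_{k+\ell}\right).
\]
The constants $\kappa$ and $\ell$ may increase finitely many times. Both properties are then preserved by $\partial_t$ and by pseudodifferential operators on $K$.

Adding $\Lie_\xi\Psi_e$ to $\psi$ changes neither $\Lin\psi$ nor the flux. Each $\xi$ below is obtained from $\psi$ by pseudodifferential operators on $K$, differentiation in $t$, and solution of constant coefficient ordinary differential equations starting at $t=0$. This gives \eqref{eq:xi}. It also shows that the modified perturbation is controlled on $[0,1]$ by the original one on $[0,1]$.

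By Lemma~\ref{lem:kg}, any part $v$ of the modified perturbation with $(\Box_0+\M)v\approx0$ is therefore negligible. Here $\alpha_0$ is any positive number below $\min(1,\Re s_-(-m_*^2))$, where $m_*^2$ is the least eigenvalue of the mass operators that occur. It remains to show that all of $\psi-(e^{2t}\sigma,0)$ is negligible after the modification.

We decompose
\begin{align*}
h&=h_\flat+2e^{2t}\sum_iA^i\,dy^i+e^{2t}\sum_{i,j}(2w\,\delta_{ij}+\omega_{ij})\,dy^idy^j,\\
G&=\sum_Jdy^J\wedge G_J.
\end{align*}
The tensor $h_\flat$ and the forms $A^i$ and $G_J$ live on $\reals\times K$, and $\omega$ is trace-free. Under $O(p)$, the scalar part $(h_\flat,w,G_\emptyset)$, the vector part $(A^i,G_i)$, the tensor $\omega$, and the $G_J$ of each length $|J|\geq2$ transform by inequivalent representations. Their equations therefore decouple.

We treat all but the scalar part here. We write $d_K$, $\delta_K$, and $*$ for the usual operators on $K$, and $\delta$ for the codifferential of $-dt^2+g_K$. A dot denotes $\partial_t$.

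\begin{lem}
There is a $\sigma$ such that $\omega-\sigma$ is negligible.
\end{lem}

\begin{proof}
The trace-free part of the Einstein equation along $\reals^p$ is $(\Box_0+\Delta)\omega\approx0$. The part of $\omega$ with mean zero on $K$ is thus negligible. The mean $\bar\omega$ satisfies $\Box_0\bar\omega\approx0$. With $\sigma=\bar\omega(0)+p^{-1}\dot{\bar\omega}(0)$ we get $\bar\omega-\sigma\approx-p^{-1}e^{-pt}\dot{\bar\omega}(0)$.
\end{proof}

\begin{lem}
The forms $dy^J\wedge G_J$ with $j=|J|\geq2$ are negligible.
\end{lem}

\begin{proof}
The equations are $dG_J\approx0$ and $\delta(e^{(p-2j)t}G_J)\approx0$. Write $G_J=e^{jt}(B+dt\wedge E)$, so that $B$ and $E$ are the components in the frame \eqref{eq:frame}. Then
\[
(\partial_t+j)B\approx d_KE,\quad(\partial_t+p-j)E\approx-\delta_KB,\quad d_KB\approx0,\quad\delta_KE\approx0.
\]
It follows that $(\Box_0+j(p-j)+\Delta)(B,E)\approx0$. This proves the claim except for the harmonic parts when $j=p$. In that case $E$ has degree $q-n$, so it has no harmonic part by (S4) and Poincar\'e duality. The harmonic part of $B$ satisfies $(\partial_t+p)B\approx0$.
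\end{proof}

For the vector part we use Bochner's identity
\begin{equation}
\label{eq:bochner}
\int_K|\Lie_Vg_K|^2=2\int_K\langle(\Delta-2\rho)V,V\rangle\qquad\text{if }\delta_KV=0.
\end{equation}
It shows that $\Delta\geq2\rho$ on coclosed one-forms, with equality exactly on Killing fields. In particular $H^1(K;\reals)=0$.

\begin{lem}
After a change of gauge, the vector part is negligible.
\end{lem}

\begin{proof}
Fix $i$. The vector field $f\partial_{y^i}$ changes $A^i$ by $df$. We choose $f$ so that $A^i(\partial_t)=0$ everywhere and $\delta_KA^i=0$ at $t=0$, normalized to have mean zero at $t=0$. Write
\[
A^i=e^{-t}A,\qquad G_i=e^t(*v+dt\wedge E),
\]
where $A$ and $v$ are one-forms on $K$.

The identity $\delta d\zeta^\flat=2\Ric(\zeta,\cdot)$ for the Killing field $\zeta=\partial_{y^i}$ of the full spacetime turns the mixed Einstein equation into
\[
\delta(e^{(p+2)t}dA^i)\approx2b\,e^{(p+1)t}v.
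\]
Its time component is $(\partial_t-1)\delta_KA\approx0$, so $\delta_KA\approx0$. Its $K$-component is then
\begin{equation}
\label{eq:vec1}
(\Box_0-p-1+\Delta)A\approx2bv.
\end{equation}

To first order the gradient of $y^i$ is $e^{-2t}\partial_{y^i}-(A^i)^\sharp$. Its contraction with $F$ is $e^{-2t}G_i-b*A^i$. The equations for the form are therefore $dG_i\approx0$ and $\delta(e^{(p-2)t}G_i-be^{pt}*A^i)\approx0$. In components,
\begin{gather*}
(\partial_t+1)*v\approx d_KE,\qquad\delta_Kv\approx0,\\
(\partial_t+p-1)E\approx-\delta_K*(v-bA),\qquad\delta_KE\approx0.
\end{gather*}
Eliminating $E$ gives
\begin{equation}
\label{eq:vec2}
(\Box_0+p-1+\Delta)v\approx b\Delta A.
\end{equation}

On coclosed eigenforms, \eqref{eq:vec1} and \eqref{eq:vec2} form a system with matrix
\[
\M(\mu)=p-1+\begin{pmatrix}\mu-2p&-2b\\-b\mu&\mu\end{pmatrix},\qquad\mu\geq2\rho.
\]
The displayed $2\times2$ matrix has real eigenvalues, since its off-diagonal entries have the same sign. Its trace is positive and its determinant is $\mu(\mu-2\rho)\geq0$. The eigenvalues of $\M$ are thus at least $p-1>0$, and so $A$ and $v$ are negligible.

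It follows that $d_KE$ and $\delta_KE$ are negligible. The harmonic part of $E$ satisfies $(\partial_t+p-1)E\approx0$, so $E$ is negligible as well.
\end{proof}

\section{The scalar part}
\label{sec:scalar}

We now complete the proof of Proposition~\ref{prop:linear}. This is where (S1)--(S3) are used.

We first fix the gauge. Write $h_\flat=-2a\,dt^2+2V\,dt+h_K$, where $V$ is a one-form on $K$. A vector field $f\partial_t+\zeta$, with $\zeta$ tangent to $K$, changes $(a,w,V,h_K)$ by
\[
(\dot f,\ f,\ \dot\zeta-d_Kf,\ \Lie_\zeta g_K).
\]
Every symmetric two-tensor on $K$ is the sum of a multiple of $g_K$, a Lie derivative of $g_K$, and a transverse trace-free tensor \cite[Lemma 4.57]{Besse}. The summands are found by solving an elliptic equation. We may therefore arrange that
\[
h_K=2r\,g_K+\tau,
\]
with $\tau$ transverse and trace-free. If $K$ is a round sphere, its first eigenfunctions have conformal Killing gradients, and we use them to remove the corresponding part of $r$.

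Next we remove the exact part of $V$ by the choice of $f$, and its Killing part by a time-dependent Killing field $\zeta$. Finally, a function $f$ of $t$ alone removes the mean of $w$. Thus $V$ is coclosed and orthogonal to the Killing fields, and $w$ has mean zero. We write
\begin{gather*}
G_\emptyset=b\left(\chi\vol_K+dt\wedge*(E+V)\right),\\
W=\dot w-a,\qquad\Theta=a+pw+(q-2)r.
\end{gather*}
The function $\chi$ has mean zero by hypothesis.

\begin{lem}
In this gauge the following equations hold:
\begin{gather}
\dot\chi\approx\dive E,\qquad d_KE\approx0,\qquad(\partial_t+p)E\approx d_K(\chi-qr+a+pw),\label{eq:form}\\
\tfrac12(\Delta-2\rho)V-d_K\left((q-1)\dot r+pw+pW\right)\approx b^2E,\label{eq:mom}\\
p\Delta w+p(p-1)W+pq\dot r+\left((q-1)\Delta-q\rho\right)r\approx b^2(\chi-qr),\label{eq:ham}
\end{gather}
and
\begin{multline}
\label{eq:KK}
\tfrac12(\Box_0+\Delta_L-2\rho)\tau+\left((\Box_0+\Delta-2\rho)r\right)g_K\\
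-\tfrac12(\partial_t+p)\Lie_Vg_K-\nabla^2\Theta\approx2p\nu(\chi-qr)g_K.
\end{multline}
\end{lem}

\begin{proof}
We compute to first order. The unit normal of the slices is $e_0=(1-a)\partial_t-V$, so the electric field is $\iota_{e_0}F=b*E$. The magnetic field has length $b(1+\chi-qr)$. The spacetime Hodge dual of $F$ is therefore
\[
\pm b\,e^{pt}\left((1+\chi-qr+a+pw)\,dt+E\right)\wedge dy^1\wedge\dots\wedge dy^p.
\]
Equations \eqref{eq:form} say that $F$ and its dual are closed.

The shape operator $\mathrm{II}$ of the slices is $1+W$ along $\reals^p$ and $\dot r+\frac12\dot\tau-\frac12\Lie_Vg_K$ along $K$. Along $K$ we find
\[
\dive\mathrm{II}=d_K\dot r+\tfrac12(\Delta-2\rho)V-p\,d_Kw,\qquad\tr\mathrm{II}=p(1+W)+q\dot r.
\]
The Codazzi equation $\dive\mathrm{II}-d\tr\mathrm{II}=\Ric(e_0,\cdot)$ now gives \eqref{eq:mom}.

The scalar curvature of the slices changes by $2(q-1)\Delta r-2q\rho r+2p\Delta w$. The quantity $(\tr\mathrm{II})^2-|\mathrm{II}|^2$ changes by $2p(p-1)W+2pq\dot r$. By the Hamiltonian constraint, their sum equals the change $2b^2(\chi-qr)$ in the squared magnetic field. This is \eqref{eq:ham}.

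The linearized Ricci tensor is half the Lichnerowicz wave operator applied to $h$, plus the symmetrized gradient of $\dive h-\frac12d\tr h$. On the components along $K$, that operator is $\Box_0+\Delta_L$, and that one-form is $-(\partial_t+p)V-d_K\Theta$. Along $K$, the right side of the Einstein equation is $(\rho+2p\nu(\chi-qr))(g_K+h_K)$. This gives \eqref{eq:KK}.
\end{proof}

\begin{lem}
The scalar part is negligible.
\end{lem}

\begin{proof}
Since $d_KE\approx0$ and $H^1(K;\reals)=0$, the coclosed part of $E$ is $\approx0$. The coclosed part of \eqref{eq:mom}, together with \eqref{eq:bochner}, then gives $V\approx0$. The transverse trace-free part of \eqref{eq:KK} is $(\Box_0+\Delta_L-2\rho)\tau\approx0$, so $\tau$ is negligible by (S3).

What remains of \eqref{eq:KK} shows that the trace-free part of $\nabla^2\Theta$ is $\approx0$. For a normalized eigenfunction with eigenvalue $\mu$, the trace-free Hessian has squared norm $\mu(\frac{q-1}{q}\mu-\rho)$. By the Lichnerowicz-Obata theorem \cite{Obata}, this vanishes only for the constants and for the first eigenspace of a round sphere. We call these eigenspaces \emph{exceptional}. On their orthogonal complement $\Theta\approx0$.

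The trace of \eqref{eq:KK} and the divergence of the last equation in \eqref{eq:form} give
\begin{align*}
(\Box_0+\Delta+m_0^2)r+q^{-1}\Delta\Theta&\approx2p\nu\chi,\\
(\Box_0+\Delta)\chi+\Delta\Theta&\approx2(q-1)\Delta r,
\end{align*}
with $m_0^2$ as in \eqref{eq:m0}. Off the exceptional eigenspaces, this is a system for $(r,\chi)$ with matrix
\[
\M(\mu)=\begin{pmatrix}\mu+m_0^2&-2p\nu\\-2(q-1)\mu&\mu\end{pmatrix},\qquad\det\M(\mu)=\mu\left(\mu-2p-2n(q-1)\nu\right).
\]
Its eigenvalues are real, are positive by (S1) and (S2), and tend to infinity with $\mu$. So $\M$ is a mass operator.

On the constants we have $\chi=0$ and $(\Box_0+m_0^2)r\approx0$, and (S1) applies. On the first eigenspace of a sphere we have $r=0$. Hence $\mu\Theta\approx2pq\nu\chi$ and $(\Box_0+\mu+2pq\nu)\chi\approx0$ there. We conclude that $r$ and $\chi$ are negligible. By \eqref{eq:form}, so is $E$.

It remains to treat $w$ and $a$. By \eqref{eq:mom}, the part of $w+W$ with mean zero is negligible. Equation \eqref{eq:ham} then shows that $(\Delta-p+1)w$ is negligible. The positive eigenvalues of $\Delta$ exceed $\rho>p$, so $w$ is negligible. Using \eqref{eq:ham} once more, and $p\geq2$, we find that $W$ is negligible. So is $a=\dot w-W$.
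\end{proof}

This proves Proposition~\ref{prop:linear}.

\section{The change of gauge}
\label{sec:step}

We now carry out one stage of the construction. Take $\alpha_0$ and $\ell$ from Proposition~\ref{prop:linear}, and set $k=k_0+\ell+5$. Take $c$ from Lemma~\ref{lem:energy}, and take $\kappa$ large enough for both results. Fix $0<\alpha<\beta<\alpha_0$, and choose $\theta,\eta>0$ with
\begin{equation}
\label{eq:theta}
(4\kappa+2)\theta<\min(\alpha,\ \beta-\alpha,\ 1-\beta),\qquad\eta=\tfrac12(\alpha_0-\beta)\theta.
\end{equation}

\begin{defn}
A \emph{state at time $s$} is a triple $(\Psi,\gamma,S)$. Here $\Psi$ is a smooth solution of \eqref{eq:einstein} on $[t_0,s]\times Z$ with the same total flux as $F_0$. The tensor $S$ vanishes for $t\geq s+1$, and \eqref{eq:gauge} holds near $t=s$. If $s=t_0$, then $\Psi$ stands for initial data satisfying the constraints and \eqref{eq:gauge}. We set
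\[
M_N=1+\|U(s)\|_N+|\gamma|_{N+2}+|S|_{N+1}.
\]
The norms of $S$ and $\Ups$ are taken over $t\geq s$.
\end{defn}

\begin{prop}
\label{prop:step}
Let $s$ be sufficiently large, and set $s'=(1+\theta)s$ and $\epsilon=e^{-(\beta-\eta)s}$. Suppose that a state at time $s$ satisfies
\begin{equation}
\label{eq:hyp}
|\gamma-\gamma_*|_{k+2}\leq c,\qquad|S|_{k+2}\leq1,\qquad\|U(s)\|_k+|\Ups|_{k+1}\leq\epsilon.
\end{equation}
Then there is a state $(\Psi',\gamma',S')$ at time $s'$, with $\Psi'$ extending $\Psi$, such that
\begin{gather}
\|U'(s')\|_0+|\Ups'|_0\leq e^{-\beta s'},\label{eq:low}\\
|\Psi'-\Psi_\gamma|_{0,[s,s']}+|\gamma'-\gamma|_0+|S'|_0\leq e^{-\alpha s'},\label{eq:mid}\\
M_N'+|\Psi'|_{N-k_0,[s,s']}\leq C_Ne^{ks}M_N\qquad\text{for all }N\geq k.\label{eq:high}
\end{gather}
\end{prop}

\begin{proof}
Let $I=[s,s'+2]$, $R=e^{\kappa\theta s}$, and $\epsilon'=e^{-\alpha_0\theta s}\epsilon$. By \eqref{eq:theta}, as $s\to\infty$,
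\begin{equation}
\label{eq:sizes}
R^4(\epsilon^2+e^{-s})\lesssim\epsilon',\qquad\epsilon'=o(e^{-\beta s'}),\qquad R^2\epsilon=o(e^{-\alpha s'}).
\end{equation}

\emph{Continuation.} By Lemma~\ref{lem:energy}(a) and a continuity argument, $\Psi$ extends over $I$ in the gauge \eqref{eq:gauge}. The hypotheses of part (b) then hold as well. The difference $\psi=\Psi-\Psi_\gamma$ satisfies
\begin{equation}
\label{eq:psi}
|\psi|_{\ell+5,[s,s+1]}\lesssim\epsilon,\qquad|\psi|_{\ell+5,I}\lesssim R\epsilon,\qquad|\psi|_{N-k_0,I}\leq C_NRM_N.
\end{equation}

\emph{Freezing.} Since $\E(\Psi)=0$, equation \eqref{eq:freeze} and Taylor's theorem show that, at each $y$,
\[
|\Lin\psi|_{\ell,I}\lesssim R^2\epsilon^2+e^{-s}.
\]
Here we identify $T_yY$ with $\reals^p$ by a $\gamma$-orthonormal frame. In the frame \eqref{eq:frame}, the operator $\Lin$ is invariant under translation in $t$. The flux of $\psi$ vanishes at each $(t,y)$.

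We apply Proposition~\ref{prop:linear} on $I$ at each $y$. By equivariance the result does not depend on the orthonormal frame. We obtain a vector field $\xi$ on $I\times Z$ and a symmetric tensor $\sigma$ on $Y$. In a local orthonormal frame the maps $\psi\mapsto\xi$ and $\psi\mapsto\sigma$ commute with $\partial_y$. Thus \eqref{eq:xi} and \eqref{eq:psi} give
\[
|\xi|_5+|\sigma|_5\lesssim R^2\epsilon,\qquad|\xi|_{N-k_0-\ell}+|\sigma|_{N-k_0-\ell}\leq C_NR^2M_N.
\]

Let us say that a tensor is $O_1(\epsilon')$ if it and its first $0$-derivatives are $O(\epsilon')$. By \eqref{eq:decay} and \eqref{eq:sizes},
\begin{equation}
\label{eq:rem}
\psi+\Lie_\xi\Psi_\gamma-(e^{2t}\sigma,0)=O_1(\epsilon')\qquad\text{for }|t-s'|\leq2.
\end{equation}
Indeed, the terms $e^{-t}\partial_y$ and the difference between $\Lie_\xi$ and $\Lie_\xi^0$ contribute only $O(e^{-s})$.

\emph{Smoothing.} Multiply $\xi$ by a cutoff equal to $1$ for $|t-s'|\leq\frac54$ and supported in $|t-s'|\leq\frac32$. Mollify the result at scale $e^{-s}$ to obtain $\tilde\xi$. Mollify $\sigma$ at the same scale to obtain $\tilde\sigma$. Then
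\begin{equation}
\label{eq:smooth}
|\tilde\xi|_5+|\tilde\sigma|_5\lesssim R^2\epsilon,\qquad|\tilde\xi|_{N+3}+|\tilde\sigma|_{N+3}\leq C_Ne^{(k_0+\ell+3)s}R^2M_N.
\end{equation}
For $|t-s'|\leq1$, the differences $\tilde\xi-\xi$ and $\tilde\sigma-\sigma$ are $O(e^{-s})$ in $C^4$.

Let $\Phi$ be the time-one flow of $\tilde\xi$, which is the identity for $|t-s'|\geq\frac74$. We set
\[
\Psi'=(g',F')=\Phi^*\Psi,\qquad\gamma'=\gamma+\tilde\sigma.
\]
Then $\Psi'$ solves \eqref{eq:einstein} and has the same total flux as $\Psi$. By Lemma~\ref{lem:flow}, $\Psi'$ differs from $\Psi+\Lie_{\tilde\xi}\Psi_\gamma$ by $O(R^4\epsilon^2)$ in $C^1$. Hence \eqref{eq:rem} gives
\begin{equation}
\label{eq:close}
\Psi'-\Psi_{\gamma'}=O_1(\epsilon')\qquad\text{for }|t-s'|\leq1.
\end{equation}

\emph{The new gauge.} The old tensor $S$ vanishes for $t\geq s+1$. In that region $g'$ therefore satisfies
\begin{equation}
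\label{eq:newgauge}
\tr_{g'}\left(\Gamma(g')-\Gamma(\Phi^*g_\gamma)\right)=0.
\end{equation}
For $t\geq s'-1$, let $S'$ be the product of $\Gamma(\Phi^*g_\gamma)-\Gamma(g_{\gamma'})$ with a cutoff equal to $1$ for $t\leq s'+\frac12$ and to $0$ for $t\geq s'+1$. Restricting $\Psi'$ to $t\leq s'$, we obtain a state $(\Psi',\gamma',S')$ at time $s'$.

By \eqref{eq:close}, we may replace $g'$ by $g_{\gamma'}$ in \eqref{eq:newgauge} at the cost of $O(\epsilon')$, for $|t-s'|\leq1$. This shows that $\Ups'=O(\epsilon')$. Together with \eqref{eq:close} and \eqref{eq:sizes}, it proves \eqref{eq:low}. The quantities in \eqref{eq:mid} are $O(R^2\epsilon)$, by \eqref{eq:psi}, \eqref{eq:smooth}, and Lemma~\ref{lem:flow}. This proves \eqref{eq:mid}.

\emph{The high norms.} Equation \eqref{eq:newgauge} is the gauge condition \eqref{eq:gauge} for the old metric $\gamma$ and the tensor $\hat S=\Gamma(\Phi^*g_\gamma)-\Gamma(g_\gamma)$. Since $R^2\leq e^s$ and $k_0+\ell+4\leq k$, Lemma~\ref{lem:flow} and \eqref{eq:smooth} give
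\[
|\hat S|_2+|\Psi'-\Psi_\gamma|_2\lesssim R^2\epsilon,\qquad|\hat S|_{N+1}+|\gamma'|_{N+2}+|S'|_{N+1}\leq C_Ne^{ks}M_N.
\]
At $t=s'-2$ the solution $\Psi'$ has the same data as $\Psi$, and these are bounded in $H^N$ by $C_NRM_N$. We apply Lemma~\ref{lem:energy}(b) to $\Psi'$ on $[s'-2,s']$, with the pair $(\gamma,\hat S)$. This bounds the $H^N$ norm of its data at $s'$, and its $C^{N-k_0}$ norm, by $C_Ne^{ks}M_N$. No derivative is lost in this step. Passing from $\gamma$ to $\gamma'$ changes $U$ only by $\tilde\sigma$ and its first $0$-derivatives. This proves \eqref{eq:high}.
\end{proof}

\section{The full solution}
\label{sec:full}

Iterating Proposition~\ref{prop:step} gives stability near future infinity. The boundary $Y$ and its metric are arbitrary.

\begin{thm}
\label{thm:infinity}
Assume \textup{(S1)--(S4)}, and let $(Y,\gamma_*)$ be a compact connected Riemannian manifold of dimension $p$. Let $0<\alpha'<\alpha_0$. There are $N$ and $T_0$ with the following property.

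Let $t_0\geq T_0$, and consider smooth data on $Y\times K$ which satisfy the constraints and have the same total flux as $F_0$. Suppose that their components in the frame \eqref{eq:frame} are within $e^{-t_0/2}$, in $H^{N+1}$, of those of the data of $\Psi_{\gamma_*}$ at time $t_0$. Then they have a smooth development $\Psi$ on $[t_0,\infty)\times Y\times K$, uniformly close to $\Psi_{\gamma_*}$. There is a smooth metric $\gamma_\infty$ on $Y$ such that
\[
|\Psi-\Psi_{\gamma_\infty}|_{l,[t,t+1]}\leq C_le^{-\alpha't}\qquad\text{for all }l\text{ and all }t\geq t_0.
\]
The same holds with $e^{-t_0/2}$ replaced by $Ce^{-t_0}$ for a fixed $C$.
\end{thm}

More precisely, the proof uses a number $\beta\in(\alpha',\alpha_0)$. The tolerance $e^{-t_0/2}$ is asserted when $\alpha'<\frac12$, in which case we take $\beta<\frac12$. For $\alpha'\geq\frac12$ only the tolerance $Ce^{-t_0}$ is asserted. We use only the latter below.

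\begin{proof}
Take $\alpha'<\alpha<\beta<\alpha_0$, and take $\theta$ and $\eta$ as in \eqref{eq:theta}. Set $L=(k+1)/\theta$, and choose $N$ so large that
\[
(L+1)(k+2)<\eta N.
\]
Let $t_j=(1+\theta)^jt_0$, where $t_0$ is large. We construct states $(\Psi_j,\gamma_j,S_j)$ at the times $t_j$ such that
\begin{equation}
\label{eq:induction}
\begin{gathered}
\|U_j(t_j)\|_0+|\Ups_j|_0\leq e^{-\beta t_j},\qquad|\gamma_j-\gamma_{j-1}|_0+|S_j|_0\leq e^{-\alpha t_j},\\
M_{N,j}\leq e^{Lt_j}.
\end{gathered}
\end{equation}

To start, let $\gamma_0=\gamma_{-1}=\gamma_*$ and $S_0=0$. Give the data unit lapse and zero shift, and determine the time derivatives of the lapse and shift from \eqref{eq:gauge}. Then $\|U_0(t_0)\|_N=o(e^{-\beta t_0})$, so \eqref{eq:induction} holds for $j=0$.

Suppose that \eqref{eq:induction} holds up to $j$. We interpolate between its low and high norms. By the choice of $N$,
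\[
\|U_j(t_j)\|_k+|\Ups_j|_{k+1}\leq e^{-(\beta-\eta)t_j},
\]
and for $i\leq j$,
\[
|\gamma_i-\gamma_{i-1}|_{k+2}+|S_i|_{k+2}\leq e^{-(\alpha-\eta)t_i}.
\]
Since $\eta<\alpha$, the sum of the last bounds over $i$ is small when $t_0$ is large. Thus \eqref{eq:hyp} holds, and Proposition~\ref{prop:step} provides the next state. The first two bounds in \eqref{eq:induction} for $j+1$ follow from \eqref{eq:low} and \eqref{eq:mid}. For the third, we take $t_0$ so large that $C_N\leq e^{t_0}$. Then
\[
M_{N,j+1}\leq e^{(k+1)t_j}e^{Lt_j}=e^{Lt_{j+1}}.
\]

The $\Psi_j$ extend one another and define a smooth solution $\Psi$ on $[t_0,\infty)\times Z$. By \eqref{eq:mid}, the metrics $\gamma_j$ converge uniformly to a limit $\gamma_\infty$. The solution is uniformly close to $\Psi_{\gamma_*}$, and $\Psi-\Psi_{\gamma_\infty}=O(e^{-\alpha t})$.

Now let $N'\geq k$ be arbitrary. We have $C_{N'}\leq e^{t_j}$ for all but finitely many $j$. So \eqref{eq:high} gives
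\[
M_{N',j}+|\Psi|_{N'-k_0,[t_{j-1},t_j]}\leq C'_{N'}e^{Lt_j},
\]
with the same $L$ for every $N'$. Interpolating with the uniform decay, we find that $\gamma_\infty$ is smooth and that every derivative of $\Psi-\Psi_{\gamma_\infty}$ is $O(e^{-\alpha't})$.
\end{proof}

\begin{note}
Assumptions (S1)--(S4) enter Theorem~\ref{thm:infinity} only through Proposition~\ref{prop:linear}. Nonlinear stability is thus reduced to a linear estimate for perturbations that are homogeneous in the expanding directions. That estimate may lose finitely many derivatives, and it may grow at any exponential rate in its dependence on the source.
\end{note}

\section{Geodesic completeness and cosmic hair}
\label{sec:complete}

It remains to pass from the two ends to the whole spacetime.

\begin{lem}
\label{lem:complete}
The solution in Theorem~\ref{thm:infinity} is future causally geodesically complete, and its slices $\{t=\mathrm{const}\}$ are Cauchy hypersurfaces.
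\end{lem}

\begin{proof}
The metric is uniformly close to $g_{\gamma_*}$. Hence $dt$ is timelike, and the components of a causal vector in the frame \eqref{eq:frame} are bounded by a multiple of its $t$-component. Since $Z$ is compact, $t$ tends to infinity along every future inextendible causal curve, and the slices are Cauchy hypersurfaces.

Let $\varpi=dt/d\varsigma>0$ along a future causal geodesic with affine parameter $\varsigma$. Then $d\varpi/d\varsigma$ is the Hessian of $t$ evaluated on the tangent vector. For the metric $g_{\gamma_\infty}$ this Hessian is $-e^{2t}\gamma_\infty\leq0$, and for $g$ it differs from this by $O(e^{-\alpha't})$. Thus $d\log\varpi/dt\leq Ce^{-\alpha't}$, so $\varpi$ is bounded. It follows that $\varsigma\to\infty$ as $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha<\alpha_0$. Near $Y_+$ we set $t=-\log x$, so that $g_X=-dt^2+e^{2t}\gamma(e^{-t})$. The data of $(g_X+g_K,F_0)$ at time $t_0$ differ from those of the model with $\gamma_*=\gamma(0)$ by at most $C_le^{-t_0}$ in each $H^l$. The same holds at $Y_-$ after reversing time.

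We apply Theorem~\ref{thm:infinity} with a rate slightly larger than $\alpha$ and with tolerance $2C_{N+1}e^{-t_0}$. We fix $t_0$ so large that it applies at both ends, and for all nearby vacua in Lemma~\ref{lem:flux}.

The region of $X\times K$ between the two slices $t=t_0$ is compact. We solve the reduced equations on a slightly larger region, in the wave gauge defined by $g_X+g_K$, and use continuous dependence on the data. Data on $\Sigma\times K$ that are close enough to the unperturbed data in a sufficiently high Sobolev norm then have a development containing both slices. The induced data there are as close as we please in $H^{N+1}$ to the unperturbed ones.

By Lemma~\ref{lem:flux}, there is a nearby vacuum $(H,g_K',b')$ with the total flux of the perturbed data. After $H$ is normalized to $1$, the data on both slices satisfy the hypotheses of Theorem~\ref{thm:infinity} for this vacuum. We attach the two resulting ends using local geometric uniqueness \cite{CB}. This gives a globally hyperbolic development with the stated asymptotics. It is causally geodesically complete by Lemma~\ref{lem:complete}, and is therefore maximal.
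\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hair}]
Take $q=2$, $n=D-2$, and $K=S^2$, and let $X$ be de Sitter space. Choose $b^2>n(n-1)/(n-2)$. By Remark~\ref{rem:examples}, assumptions (S1)--(S4) hold. By scaling we may arrange any given value $\Lambda>0$.

Theorem~\ref{thm:main} now provides an open set of data on $S^{n-1}\times S^2$ with complete developments. In each of them $|F|^2\to(b')^2>0$ uniformly at both ends. The curvature tends uniformly to that of $dS_n\times S^2$, whose Ricci tensor has two distinct eigenvalues. The development therefore approaches de Sitter space along no causal curve.
\end{proof}

\end{document}
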